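\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Linear systems of $J$-holomorphic subvarieties]{Linear systems of $J$-holomorphic subvarieties in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the moduli space of all $J$-holomorphic subvarieties of degree $d$ in $\mathbb CP^2$, including the singular and non-reduced ones. We show that it is homeomorphic to $\mathbb CP^{d(d+3)/2}$, for every degree and every tamed almost complex structure. As applications, every subvariety persists along any path of tamed almost complex structures, and is a limit of smooth curves which are holomorphic for the same $J$. The proof builds a cell-like resolution of the moduli space from an automatic transversality estimate which is uniform near multiple components.
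\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
This paper concerns the space of all $J$-holomorphic curves of a given degree in the projective plane. The almost complex structure $J$ is smooth and tamed, {\it i.e.} $\omega(v,Jv)>0$ for some symplectic form $\omega$ and all $v\ne0$. It is not assumed to be generic. Following Taubes \cite{T1}, a {\it $J$-holomorphic subvariety} of a $4$-manifold is a finite set $\Theta=\{(C_i,m_i)\}$ of distinct irreducible closed $J$-holomorphic curves with positive integer multiplicities. Its support is $|\Theta|=\cup C_i$. The subvarieties with $\sum m_i[C_i]=e$ form a compact space $\M_e=\M_e(J)$. A sequence converges in this space if the supports converge in the Hausdorff distance and the currents of integration converge weakly.

On a simply connected K\"ahler surface, $\M_e$ is a complete linear system, hence a projective space. Zhang \cite[Section 1]{Z} asked whether this remains true for tamed $J$. For sphere classes the question goes back to \cite[Question 5.25]{LZ}. Zhang answered it for primitive classes represented by a smooth $J$-holomorphic sphere in a rational surface \cite[Theorem 1.3]{Z}. In $\mathbb CP^2$ the only sphere classes are the line class $H$ and $2H$, where the answer comes from the work of Gromov \cite{Gr} and Sikorav \cite{Sik}, see \cite[Section 4.2]{Z}. The key fact in genus zero is that a curve is determined by the expected number of its points, by positivity of intersections. This fails in positive genus. There \cite[Theorem 1.4]{Z} obtains path connectedness for one class of genus one, under hypotheses on the singular members.

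We answer the question for every class in the plane.

\begin{theorem}\label{main}
Let $J$ be any tamed almost complex structure on $\mathbb CP^2$ and let $d\ge1$. Then $\M_{dH}(J)$ is homeomorphic to $\mathbb CP^l$, where $l=\frac12d(d+3)$.
\end{theorem}

To our knowledge, $\M_{dH}$ was not known to be a manifold, or even locally contractible, for arbitrary $J$ and $d\ge3$. Sikorav's gluing theorem \cite{Sik} gives Euclidean neighborhoods of nodal curves. Shevchishin \cite{Shev} and Siebert and Tian \cite{ST} study worse degenerations along suitably chosen paths of almost complex structures. Multiple components are the main difficulty there. For an arbitrary $J$, neither multiple components nor any type of singularity can be excluded.

The proof also shows that no subvariety is obstructed, whether one wants to change $J$ or to smooth it with $J$ fixed.

\begin{theorem}\label{paths}
Let $J_t$, $t\in[0,1]$, be a smooth path of $\omega$-tamed almost complex structures on $\mathbb CP^2$. Then any $\Theta_0\in\M_{dH}(J_0)$ and $\Theta_1\in\M_{dH}(J_1)$ are joined by a continuous path $\Theta_t\in\M_{dH}(J_t)$.
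\end{theorem}

\begin{theorem}\label{bertini}
For any tamed $J$ on $\mathbb CP^2$, the subvarieties which are singular or non-reduced form a subset of $\M_{dH}(J)$ of topological codimension at least two. Its complement is dense and connected.
\end{theorem}

Some positivity is needed for such results. On a rational elliptic surface one can perturb $J$ so that two given smooth fibers stay holomorphic and have invertible normal operators. They are then two isolated points of $\M_{-K}$. We also remark that the homeomorphism in Theorem \ref{main} is not canonical, and is not claimed to preserve singularity types.

Let us describe the proof. A pencil of $J$-holomorphic lines turns a subvariety into a section of a bundle of symmetric products. As Siebert and Tian observed \cite{STw,ST}, the equation for this section has only H\"older coefficients, even when the pencil map is pseudoholomorphic. Thus the implicit function theorem does not apply. Smooth replacements for the equation which respect the diagonals were introduced by Donaldson and Smith \cite{DS} in order to count curves, see also Usher \cite{U}. We use a particular replacement, in which nearby sheets are collapsed to their average. Such retractions are familiar from the theory of multiple-valued functions \cite{DLS}.

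There are then three steps. First, if the collapsing is logarithmically slow, the automatic transversality of \cite{Gr,HLS} survives, with a uniform $L^2$ bound (Theorem \ref{estimate}). This is the main new ingredient. It makes the regularized moduli spaces smooth, and it gives flows of controlled length from them to $\M_{dH}$. Second, these spaces are locally contractible, uniformly in the regularization parameter (Theorem \ref{resolvable}). Here we compare a singular point with a holomorphic model, in the spirit of Micallef and White \cite{MW}. The two steps show that $\M_{dH}$ is locally the image of a manifold under a cell-like map. Third, theorems of Edwards \cite{E}, Michael \cite{Mi} and Ferry \cite{F} show that $\M_{dH}$ is a manifold whose homeomorphism type does not depend on $J$.

Sections 2 and 3 set up the equations, and Sections 4, 5 and 6 carry out the three steps. Theorems \ref{paths} and \ref{bertini} are proved in Section 7. The results are classical for $d=1$, so we assume $d\ge2$ from now on.

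\section{$J$-holomorphic subvarieties as multisections}
In this section, we rewrite subvarieties as multi-valued sections of a line bundle. We then recall two facts on Beltrami operators.

\subsection{Pencils of lines}
Let $\Sigma=\mathbb CP^1$ and let $L\to\Sigma$ be a Hermitian holomorphic line bundle of degree one. We write $\nabla=\partial+\db$ for the Chern connection of any bundle built from $L$ and $K_\Sigma$. A point of $L$ is written $(z,w)$, or simply $w$.

A {\it structure} is a pair $\sigma=(a,b)$ of smooth fiber preserving maps
$$a:L\to\overline K_\Sigma\otimes K_\Sigma^{-1},\qquad b:L\to\overline K_\Sigma\otimes L,\qquad |a|<1.$$
Structures correspond to the almost complex structures $J_\sigma$ on $L$ which are standard on the fibers and induce the given orientation of $\Sigma$. Indeed, $T^{0,1}$ is then spanned locally by $\partial_{\bar w}$ and a vector $\partial_{\bar z}+a\partial_z+\tilde b\partial_w$. A local section is $J_\sigma$-holomorphic if and only if
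\begin{equation}\label{CR}
(\db+a(w)\partial)w=b(w),
\end{equation}
where $b$ differs from $\tilde b$ by a connection term.

Let $V=L\oplus L^2\oplus\cdots\oplus L^d$. The power sums define a map
$$N:L^{\oplus d}\to V,\qquad N(w_1,\dots,w_d)=\Big(\sum w_i,\dots,\sum w_i^d\Big),$$
which identifies $V$ with the fiberwise symmetric product of $L$. A continuous section $P$ of $V$ is a {\it multisection} if there is a finite {\it exceptional set} $S\subset\Sigma$ with the following property. Locally on $\Sigma\setminus S$ we have $P=N(w_1,\dots,w_d)$ for smooth {\it sheets} $w_i$, any two of which are equal or disjoint, and $|\nabla w|^2=\sum|\nabla w_i|^2$ is integrable on $\Sigma$. Let $\M^0(\sigma)$ be the set of multisections whose sheets satisfy \eqref{CR}. Spaces of sections of $V$ carry the uniform distance $|P-P'|_\infty$.

\begin{lemma}\label{pencil}
Let $J_t$ be a smooth path of $\omega$-tamed almost complex structures and $x\in\mathbb CP^2$. For $t$ near $t_0$ there is a smooth path of structures $\sigma_t$ and a homeomorphism, preserving $t$,
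$$\{(t,\Theta):\Theta\in\M_{dH}(J_t),\ x\notin|\Theta|\}\cong\{(t,P):P\in\M^0(\sigma_t)\}.$$
Each $\M^0(\sigma_t)$ is locally compact and finite dimensional.
\end{lemma}
\begin{proof}
By \cite{Gr,HLS}, two distinct points lie on a unique $J_t$-holomorphic line, which depends smoothly on the points and on $t$. The lines through $x$ foliate $\mathbb CP^2\setminus\{x\}$. Fix a smooth family of lines missing $x$. Each leaf is a copy of $\mathbb C$ with a marked point, its intersection with the fixed line. Hence it is a complex vector space. So $\mathbb CP^2\setminus\{x\}$ is a smooth complex line bundle of degree $H\cdot H=1$. Identifying it with $L$ gives $\sigma_t$.

Let $C$ be an irreducible compact pseudoholomorphic curve in $L$. The projection of its normalization to $\Sigma$ is non-constant and satisfies a Beltrami equation. Thus it is a branched covering. By positivity of intersections, $C$ is transverse to the fiber wherever the local degree is one. So the support of a compact subvariety is a disjoint union of smooth graphs away from finitely many fibers. Its intersections with the fibers, counted with multiplicities, define a continuous section $P$. By \eqref{CR}, $|\nabla w_i|^2$ is bounded by a multiple of the area density of the graph. Hence $P\in\M^0(\sigma_t)$.

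Conversely, the graph of $P\in\M^0(\sigma_t)$ is a closed set of finite area without isolated points, and it is a smooth pseudoholomorphic curve off a finite set. Thus it defines a subvariety \cite{T1}. Local intersection numbers with the fibers are preserved under convergence, so $(t,\Theta)\mapsto(t,P)$ is continuous. It is proper by Gromov compactness, hence a homeomorphism.

For the last statement we cancel common components, as in \cite[Lemma 2.5]{Z}. Two distinct subvarieties then leave two nonempty subvarieties without common components, which meet in at most $d^2$ points. So evaluation of $P$ at $d^2+1$ points of $\Sigma$ is a continuous injection of the locally compact space $\M^0(\sigma_t)$ into a Euclidean space.
\end{proof}

We will use the same letter for a subvariety and its multisection.

\subsection{Beltrami operators}
For a multisection $P$, the orderings $(w_1,\dots,w_d)$ of $P(z)$ form a covering $Y^\circ\to\Sigma\setminus S$ of degree at most $d!$. The symmetric group acts on it, and the sheets are single valued on it. Let $Y$ be the closed, possibly disconnected, Riemann surface completing $Y^\circ$. Bundles and metrics on $Y$ are pulled back from $\Sigma$. Integrals over $Y$ are divided by the degree, and $\|\cdot\|$ is always the $L^2$ norm. A section over $Y^\circ$ is of class $W^{1,2}$ on $Y$ if it and its gradient are square integrable.

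For such a section $f$ of a line bundle, integration by parts gives $\|\partial f\|^2\le\|\db f\|^2+C\|f\|^2$. Hence
\begin{equation}\label{basic}
\|\nabla f\|\le C\big(\|(\db+a\partial)f\|+\|f\|\big)\qquad\text{if }|a|\le\kappa<1,
\end{equation}
with $C$ independent of the covering.

We also use the similarity principle \cite{BN}. Suppose that $f\in W^{1,2}$ satisfies
\begin{equation}\label{sim}
|\db f|\le\kappa|\partial f|+U|f|,\qquad \kappa<1,\quad U\in L^q,\quad q>2.
\end{equation}
Then locally $f=e^sg(t)$, where $s\in W^{1,q'}$ for some $q'>2$, $g$ is holomorphic, and $t$ is a quasiconformal coordinate. So on each component of $Y$, either $f=0$ or the zeros of $f$ are isolated and have positive index. In particular, $f=0$ if the bundle has negative degree. Notice that \eqref{sim} for the pulled back metric implies \eqref{sim} for a smooth metric on $Y$.

\section{The regularized equation}
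In this section, we replace \eqref{CR} by an equation which is smooth in $P$, and prove estimates which do not depend on the replacement.

\subsection{Collapsing nearby sheets}
The {\it clusters} of $w\in\mathbb C^d$ are the maximal sets of indices on which the coordinates of $w$ are equal.

\begin{lemma}\label{collapse}
For small $\ep>0$ there are maps $\pi=\pi^\ep:\mathbb C^d\to\mathbb C^d$, smooth in $(\ep,w)$, which commute with permutations and with multiplication by $U(1)$. There are also smooth $U(1)$-invariant functions $\Pi=\Pi^\ep$ on $\mathbb C^d$ with values in real symmetric $d\times d$ matrices. With $\Lambda=|\log\ep|$ and $C=C(d)$, they satisfy the following.
\begin{enumerate}
\item $|\pi(w)-w|\le\ep$, $|\partial_\ep\pi|\le1$, $|d\pi|\le C$ and $|d\pi-\Pi|\le C/\Lambda$.
\item Near any $(\ep_0,w^0)$, $\pi^\ep(w)$ depends only on $\ep$ and on the averages of $w$ over the clusters of $w^0$.
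\item $\Pi_{ij}(w)=0$ if $|w_i-w_j|>\ep$. If $\xi_i=\xi_j$ whenever $|w_i-w_j|\le\ep$, then $d\pi(\xi)=\Pi\xi=\xi$.
\item $\displaystyle |d\Pi(\xi)|\le\frac C\Lambda\sum_{|w_i-w_j|\le\ep}\frac{|\xi_i-\xi_j|}{|w_i-w_j|+\ep^{2d}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rank of a partition $\nu$ of $\{1,\dots,d\}$ is $d$ minus the number of blocks. Let $A_\nu$ be the orthogonal projection of $\mathbb C^d$ which averages over each block, and let $A_\nu^\perp=1-A_\nu$. Put $r_k=\ep^{2(d-k)}$ for $0\le k\le d-1$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then
$$\chi_k(s)=\chi\Big(\frac{\log s}{\log\ep}-2(d-k)\Big)$$
equals $1$ for $s\le\ep r_k$ and $0$ for $s\ge r_k$. For $1\le k\le d-1$ define
$$T_k(x)=1-\sum_{\operatorname{rank}\nu=k}\chi_k(|A_\nu^\perp x|)A_\nu^\perp,\qquad w^{(k)}=T_k(w^{(k-1)})w^{(k-1)},$$
starting from $w^{(0)}=w$. Let $\pi(w)=w^{(d-1)}$ and $\Pi(w)=T_{d-1}(w^{(d-2)})\cdots T_1(w^{(0)})$.

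We have $|s\chi_k'(s)|\le C/\Lambda$ and $|\partial_\ep\chi_k|\le C/\ep$. So the differential of $x\mapsto T_k(x)x$ is $T_k(x)+O(1/\Lambda)$, and its $\ep$-derivative is $O(r_k/\ep)$. By induction,
$$|w^{(k)}-w|\le Cr_k,\qquad |dw^{(k)}(\xi)-\xi|\le C\sum_{|w_i-w_j|\le Cr_k}|\xi_i-\xi_j|.$$
Call a partition $\nu$ of rank $k\ge1$ {\it active} if $|A_\nu^\perp w^{(k-1)}|\le r_k$. Only active partitions contribute, and they satisfy $|A^\perp_\nu w|<2r_k$. Since $r_k\le\ep^2$, we obtain (1) and (3). The derivative of $\chi_k(|A_\nu^\perp w^{(k-1)}|)$ vanishes unless $s=|A_\nu^\perp w^{(k-1)}|$ lies in $[\ep r_k,r_k]$. In that case it is at most $C(\Lambda s)^{-1}\sum_{|w_i-w_j|\le Cs}|\xi_i-\xi_j|$. As $s\ge\ep^{2d}$, this gives (4).

It remains to prove (2) and the symmetry of $\Pi$. Fix $w$. Choose a partition $\lambda$ of the largest rank $k\ge0$ for which $|A_\lambda^\perp w|\le\ep r_k/2$. We claim:
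\begin{itemize}
\item[$(*)$] if $\nu$ has rank $j\ge k$ and $|A_\nu^\perp w|,|A_{\nu'}^\perp w|\le2r_j$, then $\nu'$ refines $\nu$.
\end{itemize}
Otherwise their join $\nu''$ has rank greater than $j$ and $|A_{\nu''}^\perp w|\le Cr_j\le\ep r_{j+1}/2$. This contradicts the choice of $\lambda$.

By $(*)$, the cluster partition of $w$ refines $\lambda$. So does every partition of rank at most $k$ which is active at or near $(\ep,w)$. Hence the steps before the $k$-th do not change $A_\lambda w$, and the $k$-th step is $A_\lambda$. Thus $T_k\cdots T_1=A_\lambda$ near $(\ep,w)$, which proves (2). Again by $(*)$, the active partitions of rank greater than $k$ form a chain together with $\lambda$. Their projections commute, so $\Pi$ is symmetric.
\end{proof}

By $U(1)$-equivariance, $\pi$ acts on the fibers of $L^{\oplus d}$. Let $\M^\ep(\sigma)$ be the set of multisections whose sheets satisfy
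\begin{equation}\label{reg}
(\db+a_i\partial)w_i=b_i,\qquad a_i=a(\pi_i^\ep(w)),\quad b_i=b(\pi^\ep_i(w)).
\end{equation}
We put $\pi^0=\mathrm{id}$, which agrees with the previous notation. We write
$$B^\ep_\sigma(\Theta,\rho)=\{P\in\M^\ep(\sigma):|P-\Theta|_\infty<\rho\}.$$

\subsection{A priori estimates}
A {\it bounded class} $\D$ is specified by constants $R$, $\Gamma$, $\kappa<1$, $p>2$ and a function $W\ge1$ in $L^p(\Sigma)$. It consists of the structures which satisfy
$$|a|\le\kappa,\qquad|d_wa|\le\Gamma,\qquad|\nabla_za|+|b|+|d_wb|\le W(z)$$
on $\{|w|\le R+1\}$. Here $d_w$ is the real derivative along the fiber and $\nabla_z$ is the horizontal derivative. A bounded class is convex. A {\it $\D$-solution} is an element of some $\M^\ep(\sigma)$, with $\ep\ge0$ and $\sigma\in\D$, whose sheets satisfy $\sup|w_i|<R$.

In Sections 3 and 4, constants depend only on $d$ and $\D$ unless we say otherwise. We write $U=C(W+|\nabla w|)$, which is a function on $\Sigma$.

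\begin{lemma}\label{apriori}
There are $q\in(2,p]$ and $\gamma>0$ such that all $\D$-solutions $P,P'$ satisfy
\begin{equation}\label{interp}
\|\nabla w\|_{L^q}\le C,\qquad|P-P'|_\infty\le C\|P-P'\|^\gamma.
\end{equation}
Moreover, a difference of sheets $f=w_i-w_j$ satisfies $|(\db+a_i\partial)f|\le U|f|$, and
\begin{equation}\label{log}
\int_{\{|f|\le s_1\}}\frac{|\nabla f|^2}{|f|^2+s_0^2}\le C\Big(1+\log\frac{s_1}{s_0}\Big)\qquad\text{for }0<s_0\le s_1.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{basic}, $\|\nabla w\|\le C$. In a local trivialization, \eqref{reg} gives $|dw_i|^2\le C\operatorname{Jac}(w_i)+CW^2$. Over a circle missing $S$ the sheets form closed curves in $\mathbb C$. By Stokes' theorem and the isoperimetric inequality, the integral of $\sum\operatorname{Jac}(w_i)$ over the enclosed disk is at most the square of their total length. Choosing a good circle of radius between $r$ and $2r$, we get
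$$\int_{D_r}|dw|^2\le\frac C{r^2}\Big(\int_{D_{2r}}|dw|\Big)^2+C\int_{D_{2r}}W^2$$
for concentric coordinate disks. Gehring's lemma \cite[Chapter V, Proposition 1.1]{Gi} turns this reverse H\"older inequality into the $L^q$ bound. So $P$ is bounded in $W^{1,q}$, and the second inequality follows by interpolation.

Since $\pi$ is Lipschitz and commutes with transpositions, $|\pi_i(w)-\pi_j(w)|\le C|f|$. Hence $(\db+a_i\partial)f=b_i-b_j-(a_i-a_j)\partial w_j$ is bounded by $U|f|$.

Take a smooth $\psi$ with $0\le\psi(s)\le(s+s_0^2)^{-1}$, with equality on $[0,s_1^2]$, which vanishes for $s\ge2s_1^2$. Let $\Psi(s)=\int_0^s\psi$. Apply Stokes' theorem on $Y$ to the $1$-form $\Psi(|f|^2)|f|^{-2}\operatorname{Im}(\bar f\nabla f)$. As the curvature of $L$ is bounded,
$$\int\psi(|f|^2)\big(|\partial f|^2-|\db f|^2\big)\le C\sup\Psi .$$
Now \eqref{log} follows from $|\nabla f|^2\le C(|\partial f|^2-|\db f|^2)+CU^2|f|^2$ and $s\psi(s)\le1$.
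\end{proof}

\subsection{Ellipticity and compactness}

\begin{lemma}\label{system}
For $\ep>0$, $\M^\ep(\sigma)$ is the set of smooth solutions of an elliptic system
\begin{equation}\label{sys}
\db P+\mathbf a(P)\partial P=\mathbf b(P).
\end{equation}
Its coefficients are smooth in $P$, $\sigma$ and $\ep$, and its linearization $\mathcal L$ has real index $2l$.
\end{lemma}
\begin{proof}
Near a point of $V$ we use the following fiberwise holomorphic coordinates. For each cluster, of size $m$ say, take the average $c$ and the sums $s_k=\sum(w_i-c)^k$ over the cluster, $2\le k\le m$. By Lemma \ref{collapse}(2) and equivariance, $a_i$ and $b_i$ are the same for all $i$ in the cluster. They are smooth functions $a_c,b_c$ of $z$ and the averages. Thus \eqref{reg} becomes
\begin{equation}\label{cluster}
(\db+a_c\partial)c=b_c,\qquad(\db+a_c\partial)s_k=0.
\end{equation}
These systems agree on overlaps, since off the diagonals each is the image of \eqref{reg} under $dN$. This defines \eqref{sys}. The eigenvalues of $\mathbf a$ have modulus less than one. So $\db+t\mathbf a\partial$ is elliptic for $0\le t\le1$, and the index is $2\sum_{k=1}^d(k+1)=2l$.

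An element of $\M^\ep(\sigma)$ is a $W^{1,q}$ solution of \eqref{sys}, hence smooth. Conversely, let $P$ be a smooth solution. Choose a local coordinate $\zeta$ and a local frame $e$ of $L$, both annihilated by $\db+a_c\partial$. Then $s_k/e^k$ is holomorphic in $\zeta$. So the sheets in the cluster are $c+ev$, where $v$ runs through the roots of a monic polynomial with coefficients holomorphic in $\zeta$. Thus $P$ is a multisection.
\end{proof}

For $\ep>0$ we take $S$ to be the set of points where distinct sheets collide. By Lemma \ref{apriori} and the similarity principle, $w_i-w_j$ has at most $d!$ isolated zeros on $Y$. So the cardinality of $S$ is bounded in terms of $d$.

\begin{lemma}\label{compact}
Let $P_n\in\M^{\ep_n}(\sigma_n)$ be $\D$-solutions with $\ep_n>0$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item $P_n$ converges uniformly to a section $P$, and the exceptional sets converge to a finite set $S_\infty$.
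\item Over an exhaustion of $\Sigma\setminus S_\infty$, the coverings $Y_n^\circ$ are identified with a fixed covering $Y^\circ_\infty$. On it the sheets converge locally uniformly, and weakly in $W^{1,q}_{loc}$.
\item If $\sigma_n\to\sigma$ smoothly and $\ep_n\to\ep\ge0$, then $P\in\M^\ep(\sigma)$. If moreover $\ep>0$, then $P_n\to P$ smoothly.
\end{enumerate}
\end{lemma}
\begin{proof}
A punctured sphere has finitely many coverings of bounded degree. So (1) and (2) follow from \eqref{interp} and the bound on $S$. For $\ep>0$, (3) is elliptic regularity for \eqref{sys}. If $\ep=0$, the limit sheets solve \eqref{CR} and have finite area. The conformal structures which they induce on $Y^\circ_\infty$ are quasiconformal to the given one, so the ends are punctures. By removal of singularities, the sheets parametrize compact $J_\sigma$-holomorphic curves. As in Lemma \ref{pencil}, the union of these curves consists of disjoint graphs away from finitely many fibers. Hence $P$ is a multisection.
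\end{proof}

\section{Uniform automatic transversality}
In this section, we show that the spaces $\M^\ep(\sigma)$ are smooth, and we construct flows between them whose speed does not depend on $\ep$.

\subsection{The main estimate}
The linearization of \eqref{reg} acts on tuples $\xi=(\xi_i)$ of sections of $L$ over $Y^\circ$ by
$$(D\xi)_i=(\db+a_i\partial)\xi_i+Q_i(d\pi(\xi))_i,\qquad Q_iv=d_wa(v)\,\partial w_i-d_wb(v).$$
Here $d_wa$ and $d_wb$ are evaluated at $\pi_i(w)$. Away from $S$, we have
\begin{equation}\label{intertwine}
\mathcal L(dN(\xi))=dN(D\xi).
\end{equation}
The formal adjoint of $D$ acts on tuples $\eta$ of sections of $K_\Sigma\otimes L^{-1}$, a bundle of degree $-3$ on $\Sigma$. For the local pairing $\operatorname{Re}\sum\xi_i\eta_i$ it is
$$(D^*\eta)_i=-\db\eta_i-\partial(a_i\eta_i)+(d\pi^TQ^T\eta)_i,\qquad Q=\operatorname{diag}(Q_i).$$
The last term couples different sheets, so the similarity principle does not apply directly. We will show that the coupling becomes diagonalizable as $\ep\to0$.

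\begin{theorem}\label{estimate}
For each bounded class $\D$ there is a constant $C$ with the following property. For every $C^\infty$-compact set $\mathcal K\subset\D$ there is $\ep_0>0$ such that
$$\|\eta\|\le C\|D^*\eta\|\qquad\text{for all }\eta\in C_c^\infty(Y^\circ)$$
at every $\D$-solution with $\sigma\in\mathcal K$ and $0<\ep\le\ep_0$.
\end{theorem}

It will be important that $C$ does not depend on $\mathcal K$.

\begin{proof}
We argue in three parts.

{\bf Part 1: A gradient bound.}

We have $|\nabla a_i|+|Q_i|\le U$. So \eqref{basic} gives $\|\nabla\eta\|\le C(\|D^*\eta\|+\|U\eta\|)$. Let $v$ be the root mean square of $|\eta|$ over the fibers of $Y\to\Sigma$. It is a Lipschitz function on $\Sigma$ with $\|\nabla v\|\le\|\nabla\eta\|$. Since $U$ is bounded in $L^q$, the H\"older and Sobolev inequalities on $\Sigma$ give
$$\|U\eta\|=\|Uv\|\le\delta\|\nabla v\|+C_\delta\|v\|$$
for any $\delta>0$. Hence
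\begin{equation}\label{grad}
\|\nabla\eta\|+\|v\|_{L^4}\le C(\|D^*\eta\|+\|\eta\|).
\end{equation}

{\bf Part 2: The limit equation.}

Suppose the theorem fails. Then for each $n$ the inequality with constant $n$ fails on some compact set $\mathcal K_n$, for arbitrarily small $\ep$. So there are $\D$-solutions $P_n\in\M^{\ep_n}(\sigma_n)$ and tuples $\eta^n$ with
$$\|\eta^n\|=1,\qquad\|D_n^*\eta^n\|\to0,\qquad\ep_n(1+\|\sigma_n\|_{C^2})\to0,$$
where the $C^2$ norm is taken over $\{|w|\le R+1\}$. Apply Lemma \ref{compact} and pass to a further subsequence. Locally on $Y_\infty^\circ$, we may assume that $a_i^n\to a_i$ uniformly and weakly in $W^{1,q}$, and that $Q_i^n\to Q_i$ weakly in $L^q$. We may also assume that $\eta^n\to\eta$ weakly in $W^{1,2}$ and strongly in each $L^s$, $s<\infty$. By lower semicontinuity, $\nabla a_i,Q_i\in L^q$ and $\eta\in W^{1,2}$ globally. The $L^4$ bound in \eqref{grad} prevents concentration near $S_\infty$, so $\|\eta\|=1$.

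By Lemma \ref{collapse}(4), and \eqref{log} with $s_0=\ep_n^{2d}$ and $s_1=\ep_n$,
$$\int|d(\Pi^{\ep_n}(w^n))|^2\le C/\Lambda_n\to0.$$
So we may assume that $\Pi^{\ep_n}(w^n)$ converges in each $L^s_{loc}$ to a {\it locally constant} real symmetric matrix $\Pi$. By Lemma \ref{collapse}(1), $d\pi^{\ep_n}(w^n)$ has the same limit. Therefore
\begin{equation}\label{limit}
-\db\eta_i-\partial(a_i\eta_i)+\sum_j\Pi_{ij}Q_j^T\eta_j=0.
\end{equation}

{\bf Part 3: Decoupling.}

The entry $\Pi_{ij}^{\ep_n}(w^n)$ is supported where $|w_i^n-w_j^n|\le\ep_n$. On this set $|a_i^n-a_j^n|\le C\ep_n$, and
$$|Q_i^n-Q_j^n|\le C\ep_n\|\sigma_n\|_{C^2}(1+|\nabla w^n|)+\Gamma|\nabla(w_i^n-w_j^n)|.$$
By \eqref{log} with $s_0=s_1=\ep_n$, the last term has $L^2$ norm $O(\ep_n)$ there. In the limit,
$$\Pi_{ij}(a_i-a_j)=0,\qquad\Pi_{ij}(Q_i-Q_j)=0.$$
Thus $\Pi$ commutes with $\operatorname{diag}(a_i)$ and with $Q^T$. So do its spectral projections.

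Take a component of $Y_\infty^\circ$ and an eigenvalue $t\in\mathbb R$ of $\Pi$ such that the projection $\eta'$ of $\eta$ to the eigenspace is nonzero. By \eqref{limit},
$$\db\eta_i'+\partial(a_i\eta_i')=tQ_i^T\eta_i'$$
for each $i$. So $\eta_i'$ satisfies \eqref{sim} in a line bundle of negative degree, and must vanish. This is a contradiction.
\end{proof}

\subsection{Smoothness and flows}
In the following, ``$\ep$ small'' means $0<\ep\le\ep_0$, where $\ep_0$ may depend on all the choices made before, including a compact family of structures.

\begin{cor}\label{onto}
At the solutions in Theorem \ref{estimate}, the following hold.
\begin{enumerate}
\item $\mathcal L$ is surjective. Hence $\M^\ep(\sigma)$ is a smooth manifold of dimension $2l$ there.
\item For every permutation equivariant $f\in L^2(Y^\circ)$ there is an equivariant $\xi$ with $D\xi=f$ and $\|\xi\|\le C\|f\|$.
\item If $\xi\in L^2$ is equivariant and $dN(D\xi)$ extends smoothly over $S$, then so does $dN(\xi)$.
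\end{enumerate}
\end{cor}
\begin{proof}
Statement (2) follows from the Riesz representation theorem and averaging over the symmetric group. Let $\beta_n\to1$ be logarithmic cutoff functions vanishing near $S$, with $\|\nabla\beta_n\|\to0$. Multiplying test sections by $\beta_n$ shows that the $L^2$ section $dN(\xi)$ satisfies \eqref{intertwine} weakly on all of $\Sigma$. This gives (3).

For (1), take a smooth section of $K_\Sigma\otimes V^*$ annihilating the image of $\mathcal L$. Its value on $N(w)$ is $\sum_ig(z,w_i)$, where $g$ is a polynomial in $w$ of degree at most $d$ without constant term. Primes will denote $w$-derivatives. By \eqref{intertwine}, the bounded tuple $\eta_i=g'(z,w_i)$ satisfies $D^*\eta=0$. Applying Theorem \ref{estimate} to $\beta_n\eta$ gives $\eta=0$.

Suppose now that $w_i$ has multiplicity $m$ on a component of $Y^\circ$, and let $2\le k\le m$. Away from $S$ the coordinates $s_k$ in \eqref{cluster} vanish identically along $P$. So in these coordinates $\mathcal L$ is block diagonal, and it acts on the variation of $s_k$ by $\db+a_i\partial$. By Taylor's formula, the component of the cokernel element dual to $s_k$ is $\phi=g^{(k)}(z,w_i)/k!$. Hence $\db\phi+\partial(a_i\phi)=0$. Since $\phi$ is a $W^{1,2}$ section of the negative bundle $K_\Sigma\otimes L^{-k}$, it vanishes. Thus $g'(z,\cdot)$ has $d$ zeros counted with multiplicities. Its degree is less than $d$, so $g=0$.
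\end{proof}

We measure differences and derivatives of structures by
$$|(a,b)|=\sup_{|w|\le R+1}|a|+\Big\|\sup_{|w|\le R+1}|b(\cdot,w)|\Big\|.$$
A {\it lift} of a parameter $s$ is a smooth vector field on a parametrized moduli space which projects to $\partial_s$. Its {\it speed} is the $L^2$ norm of the variation of $P$.

\begin{lemma}\label{flow}
On the spaces of $\D$-solutions, the following hold.
\begin{enumerate}
\item Let $\sigma_{y,s}\in\D$ be a smooth family over $[0,1]^2$ with $|\partial_s\sigma_{y,s}|\le\delta$. For small $\ep$, there is a lift of $s$ to $\bigcup_{y,s}\M^\ep(\sigma_{y,s})$ of speed at most $C(\delta+\ep)$.
\item For $\sigma\in\D$, there is a lift of $\ep$ to $\bigcup_{0<\ep\le\ep_0}\M^\ep(\sigma)$ of speed at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary \ref{onto}(1), these unions are manifolds which submerse to the parameter spaces. The derivative of \eqref{reg} in the parameter is $(\partial_sa)\partial w_i-\partial_sb$ in the first case, and $Q_i\partial_\ep\pi_i$ in the second. Its $L^2$ norm is at most $C\delta$ and $C$ respectively. By Corollary \ref{onto}(2) and (3), each point has a tangent vector of the required kind, with strict inequality for the speed. This condition is open and convex, so a partition of unity gives the lift.
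\end{proof}

We call the flow in (1) {\it transport}. By \eqref{interp} it moves points by at most $C(\delta+\ep)^\gamma$ in the uniform distance. Similarly, the flow in (2) moves points by at most $C|\ep-\ep'|^\gamma$ between the times $\ep$ and $\ep'$. By Lemma \ref{compact}, a trajectory continues as long as $\sup|w_i|$ stays away from $R$. We will always take $R$ so large that this holds on a neighborhood of the balls under consideration.

\subsection{Four free directions}
Even a multiple line moves in a family of real dimension four without splitting. We need the following version of this fact.

\begin{lemma}\label{four}
Let $\Theta\in\M^0(\sigma)$. There are $\rho_0>0$ and a continuous linear map $\Phi:C^0(\Sigma,V)\to\mathbb R^4$ which is a submersion on $B^\ep_\sigma(\Theta,\rho_0)$ for small $\ep$. On the union of these balls there is a lift of $\ep$ of bounded speed which preserves $\Phi$.
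\end{lemma}
\begin{proof}
Take an irreducible component of $\Theta$. Let $Z^\circ$ be its part over $\Sigma\setminus S$, and $Z\to\Sigma$ the completed covering, of degree $e$ and genus $g$. Let $D_Z$ be the linearization of \eqref{CR} along it. By \eqref{basic}, $D_Z^*:W^{1,2}\to L^2$ is joined to $-\db$ through semi-Fredholm operators. So it is Fredholm of index $2(1-g-3e)\le-4$. Choose $\lambda^1,\dots,\lambda^4\in C_c^\infty(Z^\circ)$ which are independent modulo its image. By Lagrange interpolation, extend them to polynomials $\lambda^\alpha(z,w)$ in $w$ of degree less than $d$, with smooth coefficients. Define $\Phi$ by
$$\Phi^\alpha(N(w))=\operatorname{Re}\int_\Sigma\sum_i\int_0^{w_i}\lambda^\alpha(z,v)\,dv .$$
This is linear in the power sums, and $\Phi^\alpha(dN(\xi))$ is the pairing of $\xi$ with $\lambda^\alpha(w)=(\lambda^\alpha(z,w_i))_i$.

We claim that for small $\rho_0$ and $\ep$, all $c\in\mathbb R^4$ and $\eta\in C_c^\infty(Y^\circ)$ satisfy
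\begin{equation}\label{aug}
\|\eta\|+|c|\le C_\Theta\Big\|D^*\eta-\sum c_\alpha\lambda^\alpha(w)\Big\|.
\end{equation}
By Theorem \ref{estimate} it suffices to bound $|c|$. If this fails, there are $P_n\to\Theta$, $\ep_n\to0$, unit vectors $c^n\to c$ and $\eta^n$ for which the norm on the right tends to zero. The $\eta^n$ are bounded by Theorem \ref{estimate}. As in Part 2 of its proof, they converge to a $W^{1,2}$ solution of \eqref{limit} with right side $\sum c_\alpha\lambda^\alpha(w)$. Since $\sigma$ is fixed, $a_i$ and $Q_i$ are now the coefficients of the linearization of \eqref{CR} along the sheets of $\Theta$. By Lemma \ref{collapse}(3), $\Pi$ couples only equal sheets, and its columns have sum one.

For $x\in Z^\circ$ not over $S_\infty$, let $\bar\eta(x)$ be the sum of $\eta_i(y)$ over all $(y,i)$ with $w_i(y)=x$. Summing the equations, we find that $D_Z^*\bar\eta$ is a positive multiple of $\sum c_\alpha\lambda^\alpha$. This contradicts the choice of the $\lambda^\alpha$, and proves \eqref{aug}.

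By duality, \eqref{aug} allows us to prescribe $\Phi(dN(\xi))$ in Corollary \ref{onto}(2), with a uniform bound. So $\Phi$ is a submersion, and the proof of Lemma \ref{flow}(2) can be carried out inside $\ker\Phi$.
\end{proof}

\section{Local contractibility}
The flows alone do not control the local topology of $\M^0(\sigma)$. In this section, we show that small balls in $\M^\ep(\sigma)$ carry no topology as $\ep\to0$.

\begin{definition}
A point $\Theta\in\M^0(\sigma)$ is {\it resolvable} if for every $\rho>0$ there is $\delta>0$ such that, for small $\ep$, the ball $B^\ep_\sigma(\Theta,\rho)$ is nonempty and $B^\ep_\sigma(\Theta,\delta)$ is contractible in it.
\end{definition}

\begin{theorem}\label{resolvable}
Every point of $\M^0(\sigma)$ is resolvable.
\end{theorem}

We first show that this property depends only on the germs of $\sigma$ and $\Theta$ at the points over $S$. Then we approximate these germs by holomorphic ones.

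\subsection{Admissible paths}
A path $\Theta_y\in\M^0(\sigma_y)$, $y\in[0,1]$, with a fixed exceptional set $S$, is {\it admissible} if
\begin{itemize}
\item $\sigma_y$ and the sheets of $\Theta_y$ are smooth in $y$, and distinct sheets stay disjoint over $\Sigma\setminus S$;
\item $\Theta_y$ is independent of $y$ near $S$;
\item $\sigma_y$ is independent of $y$ near the points of $|\Theta_y|$ over $S$.
\end{itemize}

\begin{lemma}\label{admissible}
For an admissible path there is $\delta_0>0$ and, for small $\ep$, a lift of $y$ to $\bigcup_yB^\ep_{\sigma_y}(\Theta_y,\delta_0)$ with the following property. For every $\rho>0$ there is $\delta>0$ such that, for small $\ep$, a trajectory which is $\delta$-close to $\Theta_y$ at one time exists and is $\rho$-close to $\Theta_y$ at all times. In particular, $\Theta_0$ is resolvable if and only if $\Theta_1$ is.
\end{lemma}
\begin{proof}
Here constants depend on the path. Choose compact subsurfaces $\Omega\subset\operatorname{int}\Omega'$ of $\Sigma\setminus S$ such that, outside $\Omega$, neither $\Theta_y$ nor the restriction of $\sigma_y$ to a fixed neighborhood of $|\Theta_y|$ depends on $y$. Let $\delta_0$ be small and $P\in B^\ep_{\sigma_y}(\Theta_y,\delta_0)$. Over $\Omega'$, each sheet $w_i$ is close to exactly one of the distinct sheets of $\Theta_y$, which we call $\theta_i$. Put
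$$u(y,P)^2=\ep^2+\int_{\Omega'}\sum_i|\pi_i(w)-\theta_i|^2 .$$
This function is smooth by Lemma \ref{collapse}(2). Subtracting the two equations gives $|(\db+a_i\partial)(w_i-\theta_i)|\le C|\pi_i(w)-\theta_i|$. So \eqref{basic}, applied with a cutoff function, gives
\begin{equation}\label{cacc}
\int_\Omega\sum_i\big(|w_i-\theta_i|^2+|\nabla(w_i-\theta_i)|^2\big)\le Cu^2 .
\end{equation}

Let $\xi^0_i=\partial_y\theta_i$, which is supported over $\Omega$. By Lemma \ref{collapse}(3), $d\pi(\xi^0)=\xi^0$. So the failure of $\xi^0$ to solve the linearized parametrized equation is
$$f_i=(\db+a\partial)\xi_i^0+\big(d_wa(\xi^0_i)+\partial_ya\big)\partial w_i-d_wb(\xi_i^0)-\partial_yb,$$
with all coefficients evaluated at $\pi_i(w)$. It is supported over $\Omega$. Since $\Theta_y\in\M^0(\sigma_y)$, this expression vanishes when $(\pi_i(w),\partial w_i)$ is replaced by $(\theta_i,\partial\theta_i)$. Thus $\|f\|\le Cu$ by \eqref{cacc}.

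Solve $D\xi^1=-f$ with $\|\xi^1\|\le Cu$. By Corollary \ref{onto}(3), $\dot P=dN(\xi^0+\xi^1)$ gives a tangent vector over $\partial_y$. Along it the derivative of $\pi(w)-\theta$ is $d\pi(\xi^1)$. Hence
$$|\dot u|<Cu,\qquad\|\dot P-\partial_y\Theta_y\|<Cu .$$
These conditions are open and convex, so they hold for a smooth lift.

At a point which is $\delta$-close to $\Theta_y$ we have $u\le C(\delta^{1/d}+\ep)$. By Gronwall's inequality, $\|P-\Theta_y\|\le C(\delta^{1/d}+\ep)$ along the whole trajectory. The first statement follows from \eqref{interp} and Lemma \ref{compact}. For the second, carry a small ball forward by the flow, contract it there, and carry the contraction back.
\end{proof}

\begin{cor}\label{flat}
Suppose $\sigma$ is independent of $w$ near each point of $|\Theta|$ over $S$. Then $\Theta$ is resolvable.
\end{cor}
\begin{proof}
On a thin tube around each sheet $\theta$, replace $\sigma(z,w)$ by $\sigma(z,\theta(z))$, and patch with a cutoff function. Nothing changes on $|\Theta|$ or near its points over $S$. The new structure $\sigma'$ is locally independent of $w$ near all of $|\Theta|$. The segment from $\sigma$ to $\sigma'$ is admissible, with $\Theta$ fixed. For $\sigma'$, equation \eqref{reg} does not depend on small $\ep\ge0$ near $\Theta$. So a small ball $B^\ep_{\sigma'}(\Theta,\rho)$ is independent of $\ep$ and contains $\Theta$. It is a manifold by Corollary \ref{onto}. Hence $\Theta$ is resolvable for $\sigma'$, and therefore for $\sigma$.
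\end{proof}

\subsection{Holomorphic models}

\begin{prop}\label{model}
Let $\Theta\in\M^0(\sigma)$ and let $R$ be large. There is a bounded class $\D$ with this $R$ and, for each small $r>0$, a family $\sigma^\tau\in\D$, $\Theta^\tau\in\M^0(\sigma^\tau)$, $0\le\tau\le r$, such that
\begin{enumerate}
\item $(\sigma^r,\Theta^r)=(\sigma,\Theta)$, and the family is admissible on $[\tau_1,r]$ for each $\tau_1>0$;
\item $(\sigma^0,\Theta^0)$ satisfies the hypothesis of Corollary \ref{flat};
\item $|\sigma^\tau-\sigma|+|\Theta^\tau-\Theta|_\infty\to0$ as $r\to0$, uniformly in $\tau$;
\item $|\sigma^\tau-\sigma^0|+|\Theta^\tau-\Theta^0|_\infty\to0$ as $\tau\to0$, for fixed $r$.
\end{enumerate}
\end{prop}
\begin{proof}
We make the same construction near each point $x_0\in|\Theta|$ over $S$. Take a holomorphic coordinate $z$ centered below $x_0$, and regard $a_0=a(x_0)$ as a constant in this chart. Trivialize $L$ by a frame annihilated by $\db+a_0\partial$, and write $x_0=(0,w_0)$. The function $\zeta=z-a_0\bar z$ is also annihilated by $\db+a_0\partial$. The distinct sheets $\theta_j$ through $x_0$ are single valued functions of $t=\zeta^{1/m}$ for some $m$.

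{\bf Part 1: Leading terms.}

By Lemma \ref{apriori}, the $\theta_j$ are of class $W^{1,q}$ in $t$, hence H\"older. A difference $f=\theta_j-\theta_k$ satisfies $|f_{\bar t}+\mu f_t|\le U'|f|$, with $U'\in L^q$ and
$$\mu=\frac{a(\theta_j)-a_0}{1-\bar a_0a(\theta_j)}\Big(\frac{\bar t}t\Big)^{m-1}.$$
The coefficient $\mu$ is H\"older and vanishes at $0$. So it has an isothermal coordinate of class $C^{1,\alpha}$ of the form $t+O(|t|^{1+\alpha})$. The similarity principle in this coordinate gives, for $j\ne k$,
$$\theta_j-\theta_k=t^{\nu_{jk}}u_{jk},\qquad\nu_{jk}\ge1,\qquad u_{jk}(0)\ne0,$$
where $u_{jk}\in W^{1,q'}$ for some $q'>2$. By H\"older's inequality, $|\nabla u_{jk}|$ is in $L^p$ for some $p>2$ in the variable $z$ as well.

Put $\nu_{jj}=\infty$. For $\nu\ge1$, let $c_{j,\nu}$ be the average of $\lim_{t\to0}t^{-\nu}(\theta_j-\theta_k)$ over all $k$ with $\nu_{jk}\ge\nu$. Define the polynomials $\theta_j'=w_0+\sum_\nu c_{j,\nu}t^\nu$. For $\nu\le\nu_{jk}$, the averages defining $c_{j,\nu}$ and $c_{k,\nu}$ are over the same set. Hence
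$$\theta_j'-\theta_k'=t^{\nu_{jk}}u'_{jk},\qquad u_{jk}'(0)=u_{jk}(0),$$
with $u'_{jk}$ a polynomial. The construction is canonical, so the deck transformations of $t\mapsto t^m$ permute the $\theta'_j$ as they permute the $\theta_j$.

Fix $0<\alpha\le1/(2m)$ so small that $\theta_j-w_0$ and $u_{jk}-u_{jk}(0)$ are $O(|z|^\alpha)$. Near each point of $S$ let
$$W_0=1+|z|^{\alpha-1}+\sum|\nabla\theta_j|+\sum|\nabla u_{jk}|,$$
summed over all the points $x_0$ in the fiber, and let $W_0=1$ elsewhere. Then $W_0\in L^p$ for some $p>2$. The constants below do not depend on $r$ or $\tau$.

{\bf Part 2: Interpolation.}

Let $\beta$ be a smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\begin{align*}
\chi&=\beta(|z|/r)-\beta(|z|/\tau),\\
\hat\chi&=\beta(|z|/r)\beta(|w-w_0|/r^\alpha)-\beta(|z|/\tau)\beta(|w-w_0|/\tau^\alpha),
\end{align*}
where the second terms are omitted if $\tau=0$. Both take values in $[0,1]$. Let $\Theta^\tau$ have the sheets $\theta_j^\tau=(1-\chi)\theta_j+\chi\theta'_j$, with the old multiplicities. Since $|\nabla\chi|\le C/|z|$, we have $|\nabla\theta_j^\tau|\le CW_0$ and
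\begin{equation}\label{diff}
\theta_j^\tau-\theta_k^\tau=t^{\nu_{jk}}u^\tau_{jk},\qquad|u^\tau_{jk}-u_{jk}(0)|\le C|z|^\alpha,\qquad|\nabla u_{jk}^\tau|\le CW_0 .
\end{equation}
In particular, distinct sheets stay disjoint when $r$ is small.

Let $\tilde a=(1-\hat\chi)a+\hat\chi a_0$ and $\tilde b=(1-\hat\chi)b$. On the support of the term of $\hat\chi$ with scale $s\in\{r,\tau\}$ we have $|z|\le2s$ and $|a-a_0|\le Cs^\alpha$. The $w$-derivative of this term is $O(s^{-\alpha})$ and its $z$-derivative is $O(s^{-1})$. Hence
$$|d_w\tilde a|\le C,\qquad|\nabla_z\tilde a|+|\tilde b|+|d_w\tilde b|\le CW_0,$$
and $|\tilde a|$ is bounded away from $1$.

{\bf Part 3: Correcting the error.}

Let $\tilde a_j,\tilde b_j$ be the values of $\tilde a,\tilde b$ along $\theta_j^\tau$, and let $F_j=(\db+\tilde a_j\partial)\theta_j^\tau-\tilde b_j$. Then $|F_j|\le CW_0$. It vanishes for $|z|\ge2r$. It also vanishes near $z=0$, where either nothing has changed ($\tau>0$) or everything is holomorphic in $t$ ($\tau=0$). With $f=\theta_j^\tau-\theta_k^\tau$, we have
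$$F_j-F_k=(\db+a_0\partial)f+(\tilde a_j-a_0)\partial f+(\tilde a_j-\tilde a_k)\partial\theta_k^\tau-(\tilde b_j-\tilde b_k).$$
Now $(\db+a_0\partial)t=0$ and $|\tilde a_j-a_0|\le C|z|^\alpha$. So \eqref{diff} gives
\begin{equation}\label{lip}
|F_j-F_k|\le CW_0|\theta_j^\tau-\theta_k^\tau|.
\end{equation}
This also holds for sheets through different points $x_0$, as they stay a fixed distance apart.

Let $j$ now run over all distinct sheets, and define
$$F(z,w)=\sum_j\phi_jF_j,\qquad\phi_j=\frac{|w-\theta_j^\tau|^{-2}}{\sum_k|w-\theta_k^\tau|^{-2}} .$$
This is smooth and single valued, and it equals $F_j$ along $\theta_j^\tau$. We have $|d_w\phi_j|\le4/|w-\theta_j^\tau|$. If $\theta_k^\tau$ is the sheet nearest to $w$, then $|\theta_j^\tau-\theta_k^\tau|\le2|w-\theta_j^\tau|$. Since $d_wF=\sum(F_j-F_k)d_w\phi_j$, \eqref{lip} gives $|F|+|d_wF|\le CW_0$.

Put $\sigma^\tau=(\tilde a,\tilde b+F)$. These structures lie in one bounded class, and $\Theta^\tau\in\M^0(\sigma^\tau)$. Properties (1) and (2) hold by construction. The differences in (3) and (4) are supported over $|z|\le2s$, with $s=r$ and $s=\tau$ respectively. There the sheets and the first components of the structures differ by $O(s^\alpha)$, and the second components by at most $CW_0\in L^2$. This proves (3) and (4).
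\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvable}]
Let $0<\rho\le1$, and use transport in the class $\D$ of Proposition \ref{model}. We make the following choices in order, with $\ep$ always chosen last.

\begin{itemize}
\item Choose $r$ so that $|\Theta^\tau-\Theta|_\infty<\rho/4$ for all $\tau$, and so that transport along the segment from any convex combination of the $\sigma^\tau$ to $\sigma$ moves points by less than $\rho/4$. This is possible because the constant in Lemma \ref{flow} depends only on $\D$.
\item By Corollary \ref{flat}, choose $\delta_1<\rho/4$ so that $B^\ep_{\sigma^0}(\Theta^0,\delta_1)$ is contractible in the nonempty set $B^\ep_{\sigma^0}(\Theta^0,\rho/4)$.
\item Choose $\tau_1>0$ so that $|\Theta^{\tau_1}-\Theta^0|_\infty<\delta_1/3$, and so that transport along the segment from $\sigma^{\tau_1}$ to $\sigma^0$ moves points by less than $\delta_1/3$.
\item By Lemma \ref{admissible}, choose $\delta$ so that trajectories starting in $B^\ep_\sigma(\Theta,\delta)$ stay $\delta_1/3$-close to $\Theta^\tau$ for $\tau_1\le\tau\le r$.
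\end{itemize}

Transport from $\sigma^0$ to $\sigma$ shows that $B^\ep_\sigma(\Theta,\rho)$ is nonempty. Now move $B^\ep_\sigma(\Theta,\delta)$ along the admissible path to $\sigma^{\tau_1}$, transport it to $\sigma^0$, and contract it there. After reparametrization, this gives a smooth path $\sigma_y$ starting at $\sigma$, and a continuous family
$$G_y:B^\ep_\sigma(\Theta,\delta)\to B^\ep_{\sigma_y}(\Theta,\rho/2),$$
where $G_0$ is the inclusion and $G_1$ is constant. Apply Lemma \ref{flow}(1) to the family $(1-s)\sigma_y+s\sigma$, and let $T_y$ be the time one map. Then $T_yG_y$ is a null-homotopy of $T_0G_0$ in $B^\ep_\sigma(\Theta,\rho)$. The trajectories with $y=0$ lie in $\M^\ep(\sigma)$, and they join the inclusion to $T_0G_0$.
\end{proof}

\section{$\M_{dH}=\mathbb CP^l$}
In this section, we prove Theorem \ref{main}. We first show that $\M_{dH}$ is a manifold, and then let $J$ vary.

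\subsection{Results from geometric topology}
A nonempty compact subset of a manifold is {\it cell-like} if it is contractible in each of its neighborhoods. Such a set is connected, and it is not a closed submanifold of positive dimension. A proper surjection is cell-like if its point inverses are. A metric space has the {\it disjoint disks property} if any two maps of the $2$-disk into it can be approximated by maps with disjoint images. We use three theorems.

\smallskip
{\bf (A)} {\it Let $h:M\to X$ be a cell-like map from an $n$-manifold without boundary onto a finite dimensional metric space. Then $X$ is an ANR, and every map from a finite polyhedron to $X$ can be approximated by maps which factor through $h$} \cite{La,Da}. {\it If $n\ge5$ and $X$ has the disjoint disks property, then $X$ is homeomorphic to $M$} \cite{E}.

\smallskip
{\bf (B)} {\it Let $z\mapsto X_z$ be a lower semicontinuous family of nonempty closed subsets of a complete metric space, over a compact metric space $Z$ of dimension at most $k+1$. Suppose the family is equi-$LC^k$. Then a continuous selection over a closed subset of $Z$ extends to a neighborhood of it. It extends to $Z$ if every $X_z$ is $k$-connected} \cite[Theorem 1.2]{Mi}.

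Here equi-$LC^k$ means that each neighborhood $O$ of a point of $\bigcup X_z$ contains a neighborhood $O'$ of that point such that, for all $z$, spheres of dimension at most $k$ in $X_z\cap O'$ are null-homotopic in $X_z\cap O$.

\smallskip
{\bf (C)} {\it Let $M$ be a closed connected topological $n$-manifold with a metric, $n\ge5$. There is $\delta>0$ such that every map from $M$ onto a closed $n$-manifold, whose point inverses have diameter less than $\delta$, is homotopic to a homeomorphism} \cite{F}.

\smallskip
Notice that $2l\ge10$, since $d\ge2$.

\subsection{The moduli space is a manifold}
Let $\sigma$ be a structure given by Lemma \ref{pencil}.

\begin{prop}\label{resolution}
Let $\Theta\in\M^0(\sigma)$, $\rho>0$ and $X=B^0_\sigma(\Theta,\rho)$. For small $\ep$ there is a continuous map $h_\ep:B^\ep_\sigma(\Theta,3\rho)\to\M^0(\sigma)$ which moves points by at most $C\ep^\gamma$, and whose restriction $h_\ep^{-1}(X)\to X$ is cell-like. If $\rho$ is small, we can arrange that $\Phi\circ h_\ep=\Phi$, with $\Phi$ as in Lemma \ref{four}.
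\end{prop}
\begin{proof}
Use the lift of $\ep$ from Lemma \ref{flow}(2), or from Lemma \ref{four} if $4\rho\le\rho_0$. Let $\varphi_{\ep,\ep'}$ be its flow from time $\ep$ to time $\ep'$. For small $\ep$ and $\ep'$, it is defined on the ball of radius $3\rho$ and moves points by at most $C|\ep-\ep'|^\gamma$. So $h_\ep=\lim_{\ep'\to0}\varphi_{\ep,\ep'}$ exists as a uniform limit. It takes values in $\M^0(\sigma)$ by Lemma \ref{compact}, and $h_{\ep'}\varphi_{\ep,\ep'}=h_\ep$ on the ball of radius $2\rho$. The preimage of a compact subset of $X$ is closed in the closed ball of radius $3\rho/2$, which is compact. Thus $h_\ep$ is proper over $X$.

Let $\Theta'\in X$. By Theorem \ref{resolvable}, it is a limit of points of $\M^{\ep'}(\sigma)$ with $\ep'\to0$. Flowing them back to time $\ep$, we see that $\Theta'$ is in the closure of the image of $h_\ep$. By properness it is in the image.

Also by properness, the sets $O_s=h_\ep^{-1}(B_\sigma^0(\Theta',2s))$ form a neighborhood basis of $h_\ep^{-1}(\Theta')$. Choose $\delta$ so that $B^{\ep'}_\sigma(\Theta',\delta)$ is contractible in $B^{\ep'}_\sigma(\Theta',s)$ for small $\ep'$. If $\ep'$ is small enough, $\varphi_{\ep,\ep'}$ maps $h_\ep^{-1}(\Theta')$ into the first ball, and $\varphi_{\ep',\ep}$ maps the second ball into $O_s$. Hence $h_\ep^{-1}(\Theta')$ is contractible in $O_s$.
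\end{proof}

The next argument is modeled on the fact that the product of a resolvable space with $\mathbb R^2$ has the disjoint disks property, see \cite{Da,E}. The map $\Phi$ replaces the projection to the Euclidean factor.

\begin{theorem}\label{manifold}
For every tamed $J$, $\M_{dH}(J)$ is a closed topological manifold of dimension $2l$.
\end{theorem}
\begin{proof}
Take $\rho$ small in Proposition \ref{resolution}, fix a small $\ep$, and write $h:M\to X$ for the cell-like map. By Lemma \ref{pencil} and (A), it suffices to show that $X$ has the disjoint disks property.

By (A), two disks in $X$ can be approximated by $hg_1$ and $hg_2$, with $g_i:D^2\to M$ smooth. Since $\Phi$ is a submersion on $M$, we may assume by transversality that $\Phi g_1(x)=\Phi g_2(y)$ holds only for finitely many pairs $(x_k,y_k)$. As $\Phi h=\Phi$, the two disks in $X$ can meet only at these pairs. We will remove such intersections without changing $\Phi g_1$.

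Suppose $hg_1(x_k)=hg_2(y_k)=\Theta'$. Let $M'$ be the component through $g_1(x_k)$ of a level set of $\Phi$ in $M$. It is a properly embedded submanifold of dimension $2l-4>0$. It contains the connected set $h^{-1}(\Theta')$. The two sets are not equal, since otherwise $M'$ would be a cell-like closed manifold. So for any neighborhood $O$ of $\Theta'$ there is a path in $M'\cap h^{-1}(O)$ from $g_1(x_k)$ to a point outside $h^{-1}(\Theta')$. We take $O$ so small that it contains none of the points $hg_2(y_j)$ other than $\Theta'$.

There is a flow $\psi_s$ on $M$ which preserves $\Phi$, has compact support in $h^{-1}(O)$, and takes $g_1(x_k)$ to the end of this path at time one. Replace $g_1(x)$ by $\psi_{\beta(x)}(g_1(x))$, where $\beta$ is a bump function with $\beta(x_k)=1$ which vanishes at all $x_j\ne x_k$. This removes all intersections at $x_k$, and it changes $hg_1$ by at most the diameter of $O$. After finitely many such steps the disks are disjoint.
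\end{proof}

\subsection{Varying the almost complex structure}
Let $J_t$, $t\in[0,1]$, be a smooth path of $\omega$-tamed almost complex structures. By Gromov compactness, the pairs $(t,\Theta)$ with $\Theta\in\M_{dH}(J_t)$ form a compact metrizable space $\mathcal X$. Denote its fibers by $X_t$.

\begin{prop}\label{equi}
The family $t\mapsto X_t$ is lower semicontinuous, and it is equi-$LC^k$ for every $k$.
\end{prop}
\begin{proof}
Work near $(t_0,\Theta)$ in the chart of Lemma \ref{pencil}, and let $\rho>0$. By Theorem \ref{resolvable}, choose $\delta<\rho/12$ so that $B^\ep_{\sigma_{t_0}}(\Theta,3\delta)$ is contractible in the nonempty set $B^\ep_{\sigma_{t_0}}(\Theta,\rho/4)$ for small $\ep$. For $t$ close to $t_0$ and small $\ep$, transport between $\sigma_{t_0}$ and $\sigma_t$ moves points by less than $\delta$, in both directions. So $B^\ep_{\sigma_t}(\Theta,\rho/2)$ is nonempty, and $B^\ep_{\sigma_t}(\Theta,2\delta)$ is contractible in it.

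Fix such a $t$, and take $\ep$ so small that the map $h_\ep$ for $\sigma_t$ moves points by less than $\delta$. Then $B^0_{\sigma_t}(\Theta,\rho)$ is nonempty. This proves lower semicontinuity. By (A), a sphere in the manifold $B^0_{\sigma_t}(\Theta,\delta)$ is homotopic there to $h_\ep g$, where $g$ is a sphere in $B^\ep_{\sigma_t}(\Theta,2\delta)$. Applying $h_\ep$ to a null-homotopy of $g$ contracts it in $B^0_{\sigma_t}(\Theta,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Gr,T}, we may assume after a diffeomorphism that $J$ is tamed by the Fubini--Study form. Join the standard complex structure to $J$ by a smooth path of tamed structures. Then $X_0=\mathbb CP^l$. By compactness and lower semicontinuity, all $X_t$ are nonempty. It suffices to show that $X_t$ is homeomorphic to $X_{t_0}$ for $t$ close to $t_0$.

Apply (B) over $X_{t_0}\times[0,1]$, starting from the identity on $X_{t_0}\times\{t_0\}$. For $t$ near $t_0$ we obtain maps $g_t:X_{t_0}\to X_t$, which converge uniformly in $\mathcal X$ to the identity as $t\to t_0$. In particular, their point inverses become arbitrarily small.

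By compactness, $X_t$ lies in a small neighborhood of $X_{t_0}$. So by the equi-$LC^0$ property, every point of $X_t$ is joined to the image of $g_t$ by a short path. The components of $X_{t_0}$ are a positive distance apart. Hence $g_t$ induces a bijection on components. Since $X_{t_0}$ is a manifold, a neighborhood of it in $\mathcal X$ retracts onto it. The composition of $g_t$ with this retraction is close to the identity, hence homotopic to it. So $g_t$ has nonzero degree modulo two on each component, and is surjective. By (C), applied to each component, $X_t$ is homeomorphic to $X_{t_0}$.
\end{proof}

\section{Applications}
In this section, we prove the two remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{paths}]
Each $X_t$ is path connected by Theorem \ref{main}. By Proposition \ref{equi} and (B) with $k=0$, the given selection over $\{0,1\}$ extends to $[0,1]$.
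\end{proof}

\begin{proof}[Proof of Theorem \ref{bertini}]
Let $g_e=\frac12(e-1)(e-2)$ and $l_e=\frac12e(e+3)=3e-1+g_e$. An irreducible curve of degree $e$ is the image of a simple $J$-holomorphic map. Let $g$ be its genus and $c$ the number of its critical points, counted with multiplicities. By the adjunction formula \cite{MW}, $g+c\le g_e$, and $g<g_e$ if the curve is singular.

Near this map, the space of unparametrized maps of genus $g$ embeds in a Euclidean space of dimension $2c+\dim\ker D^N$. Here $D^N$ is a real Cauchy--Riemann operator on a line bundle of degree $3e+2g-2-c$, see \cite{IS} and \cite[Section 3]{We}. If $c<3e$, this operator is onto by \cite{HLS}, and its kernel has dimension $2(3e-1+g-c)$. Otherwise, allowing poles to raise the degree to $2g-1$ shows that the kernel has dimension at most $2g$. So the space of maps has dimension at most
$$2\max\{3e-1+g,\ g+c\}.$$
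This is at most $2l_e$, and at most $2l_e-2$ for singular curves.

If a reducible or non-reduced subvariety of degree $d$ has distinct components of degrees $e_i$, then $\sum l_{e_i}\le l-1$. Thus the singular or non-reduced subvarieties form a countable union of compact sets of dimension at most $2l-2$. By the sum theorem, this union has dimension at most $2l-2$. In a connected manifold of dimension $2l$, such a set has dense and connected complement \cite[Chapters III and IV]{HW}. Theorem \ref{main} completes the proof.
\end{proof}

\end{document}
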